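# GEODESIC FOLIATIONS and TIGHT CONTACT STRUCTURES on 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

Gluck proved that the 2-planes orthogonal to a great circle fibration of the round 3-sphere form a tight contact structure. We extend this to every geodesic foliation of every closed 3-manifold with sectional curvatures between $0.249$ and $1$. This also carries the contact sphere theorem below quarter pinching and weakens its compatibility hypothesis. The proof uses holomorphic disks over the unit tangent bundle to show that an overtwisted disk forces a closed geodesic of Morse index at most one.

**MAIN THEOREM.** Let $F$ be a smooth foliation of a closed Riemannian 3-manifold $M$ by geodesics, not necessarily closed, and let $\xi_F$ be the field of 2-planes orthogonal to its leaves.

**(a)** If $\xi_F$ is a contact structure, and every contractible closed geodesic in $M$ has Morse index at least $2$, then $\xi_F$ is universally tight.

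**(b)** If the sectional curvatures of $M$ satisfy $0.249\le K\le 1$, then both hypotheses of (a) hold. Thus $\xi_F$ is a tight contact structure, and the universal cover of $(M,\xi_F)$ is the standard contact 3-sphere.

Closed geodesics are understood to be nonconstant, and may be multiply covered.

## An overview of the proofs.

**What was known.** The theorem of [Gluck, 2018] is the case of the round $S^3$ in (b). It fails on spheres of higher dimension [Gluck - Yang, 2019].

In dimension three, $\xi_F$ is contact whenever the Ricci curvature is positive [Aazami, 2015; Harris - Paternain, 2016]. When it is contact, [Becker, 2024] proves it tight if the flow along $F$ is periodic, isometric, or free and proper. That paper leaves the quarter-pinched case undecided.

Let $A$ be the unit vector field along $F$ and $\alpha$ its dual one-form. The metric is called *compatible* if $*d\alpha$ is a nonzero constant multiple of $\alpha$. For compatible metrics, tightness was proved under $4/9$-pinching in [Etnyre - Komendarczyk - Massot, 2012], and for $1/4<K\le 1$ in [Ge - Huang, 2016], where the optimality of $1/4$ is left open.

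Part (b) drops compatibility and shows that $1/4$ is not optimal. Part (a) assumes no curvature bound. For example, it applies to every metric without conjugate points, since these have no contractible closed geodesics.

**The plan.** The graph of $A$ is a copy of $(M,\xi_F)$ inside the unit tangent bundle, and it is invariant under the geodesic flow. So we prove the following two statements.

**Proposition 1.** Let $Y$ be a closed 5-manifold with a contact form $\lambda$ and a trivialization of the complex determinant line of $\ker\lambda$. Suppose every contractible closed Reeb orbit has lower Conley–Zehnder index at least $2$. Then every closed 3-dimensional contact submanifold $\Lambda\subset Y$ which is invariant under the Reeb flow is tight.

**Proposition 2.** In a closed simply connected 3-manifold with $0.249\le K\le 1$, every closed geodesic has Morse index at least $2$.

## Acknowledgments.

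The proofs build on the following earlier ideas.

Filling an overtwisted disk by holomorphic disks in a symplectization is the method of [Hofer, 1993], following Gromov and Eliashberg. Its combination with index bounds appears in [Hofer - Wysocki - Zehnder, 1999]. Our boundary condition is a variant of the plastikstufe of [Niederkrüger, 2006]; see also [Albers - Hofer, 2009] and [Niederkrüger - Presas, 2010]. Intersections with the holomorphic hypersurface over an invariant contact submanifold are used in [Ekholm - Etnyre - Ng - Sullivan, 2013] and [Côté - Fauteux-Chapleau, 2020].

Proposition 2 is classical for $1/4<K\le1$. The idea of passing below $1/4$ by combining Klingenberg's lifting argument with control of holonomy is due to [Abresch - Meyer, 1994]. We measure holonomy with nearly flat connections like those of [Ruh, 1971].

## Tools to be used in the proofs.

### (1) Positive Ricci curvature makes $\xi_F$ contact.

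We recall the argument for the result cited above. The flow of $A$ preserves $\alpha$. So if $\alpha\wedge d\alpha$ vanishes at a point, it vanishes along the whole leaf. There $\nabla A$ is symmetric on $\xi_F$, and the Riccati equation gives
$$(\operatorname{div}A)'\le-\tfrac12(\operatorname{div}A)^2-\operatorname{Ric}(A,A).$$
On a closed manifold with $\operatorname{Ric}>0$, this would make $\operatorname{div}A$ blow up in finite time.

### (2) The index of a closed geodesic.

Let $Y$ be the unit tangent bundle of an oriented manifold $M$, with projection $\pi$ and contact form $\lambda_v=\langle v,d\pi(\cdot)\rangle$. Its Reeb flow is the geodesic flow. The contact hyperplane at $v$ is $v^\perp\otimes\mathbb C$, so the orientation of $v^\perp$ trivializes its determinant line.

In this trivialization, the Morse index of a closed geodesic equals its *lower* Conley–Zehnder index, that is, the maximal lower semicontinuous extension of the index $CZ$ of nondegenerate orbits [Duistermaat, 1976; Liu, 2005].

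### (3) Holomorphic curves.

Let $(Y,\lambda)$ be as in Proposition 1, with symplectization $W=(\mathbb R\times Y,\,d(e^t\lambda))$. An almost complex structure is *adapted to* $\lambda$ if it is $\mathbb R$-invariant, sends $\partial_t$ to the Reeb field, and restricts to a $d\lambda$-compatible structure on $\ker\lambda$. Then $e^t$ is strictly plurisubharmonic.

Let $J$ be compatible with the symplectic form and adapted to a nondegenerate contact form near the negative end. Let $N\subset W$ be a totally real 3-manifold. A *punctured disk* is a $J$-holomorphic map of the closed disk, minus $m\ge0$ interior points, with boundary in $N$ and asymptotic at the punctures to closed Reeb orbits $\gamma_1,\dots,\gamma_m$ at $t=-\infty$.

**Intersections.** Near any point where a $J$-curve meets an almost complex submanifold, either the curve lies in the submanifold or the intersection is isolated. In real codimension two, isolated intersections count positively, and so persist under $C^0$-small perturbation of the curve [McDuff - Salamon, 2012; Cieliebak - Mohnke, 2007].

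**Transversality.** Perturb $J$ generically in a relatively compact open set $\mathcal O$. Then every punctured disk with an injective point mapped into $\mathcal O$ is regular. Near it, the space of unparametrized punctured disks is a manifold of dimension
$$\operatorname{Maslov}(\text{boundary loop})-\sum_i CZ(\gamma_i),$$
both terms being computed in the given trivialization [McDuff - Salamon, 2012; Wendl, 2016]. The usual Euler characteristic term vanishes because $\dim W=6$.

**Compactness.** Consider a sequence of unpunctured disks with bounded area, with $t$ bounded above, and with boundaries in a compact subset of $N$. A subsequence converges to a stable holomorphic building. Its top level consists of disks and spheres in $W$, possibly with negative punctures [Bourgeois et al, 2003; for the boundary, Frauenfelder - Zehmisch, 2015].

### (4) Morse theory of loops.

Metrics with only nondegenerate closed geodesics are $C^\infty$-dense [Anosov, 1982]. For such a metric, only finitely many closed geodesics have length below a given bound. As $\ell$ passes the length of one of index $i$, the space of loops of length less than $\ell$ changes, up to homotopy, by attaching an $i$-disk bundle over a circle [Klingenberg, 1978]. In particular, components are created only at index $0$ and are joined only at index $1$.

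## Set up for proving Proposition 1.

Suppose that $\Lambda$ is overtwisted. We will construct a compact one-manifold with exactly one boundary point.

**The overtwisted disk.** Some open set $U\subset\Lambda$ is a cylindrical neighborhood of $\{z=0,\ r\le\pi\}$ in $\mathbb R^3$, with contact structure $\ker(\cos r\,dz+r\sin r\,d\theta)$. After shrinking $U$, choose a contact form $\alpha_1$ on $\Lambda$ which on $U$ is a positive multiple
$$\alpha_1=a(r)\,dz+b(r)\,d\theta$$
of this form, with $a=1$ for $r\le1$. In the coordinate $w=\sqrt{r\tan r}\,e^{i\theta}$ we then have $\alpha_1=dz+|w|^2d\theta$ for $r\le 1$.

Let $D=\{z=h(r),\ r\le\pi\}$, where $h$ is small, $h=0$ for $r\le1$, and $h'(\pi)\ne0$. Then
$$\alpha_1|_D=b(r)\,d\vartheta\quad\text{for }0<r<\pi,\qquad \vartheta=\theta+\int_0^r \frac{ah'}{b}\,dr,$$
and $b>0$ in this range. The form $\alpha_1|_D$ vanishes at $r=0$, and is a nonzero multiple of $dr$ at $r=\pi$.

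**A product chart.** By the contact neighborhood theorem [Geiges, 2008], $\ker\lambda$ has a contact form $\lambda_1$ which near $\Lambda$ equals $\alpha_1$ plus $\rho^2$ times a connection form on the symplectic normal bundle. Here $\rho$ is the fibre radius. The Reeb flow of $\lambda_1$ preserves $\Lambda$. Taking the connection trivial over $U$, we get
$$\lambda_1=\alpha_1+\rho^2d\varphi\quad\text{on }U\times B,\qquad B=\{\zeta=\rho e^{i\varphi}:\rho<\varepsilon\}.$$

From now on we write the symplectization as $W=(\mathbb R\times Y,\,d(e^t\lambda_1))$, and we put $H=\mathbb R\times\Lambda$.

Choose $J_U$ on $\mathbb R\times U$ adapted to $\alpha_1$, and given on $\ker\alpha_1$ for $r\le1$ by lifting multiplication by $i$ from the $w$-plane. Then choose $J_1$ on $W$ adapted to $\lambda_1$ and preserving $TH$. Over $U\times B$, we require it to be the sum of $J_U$ on $\ker\alpha_1$ and $i$ on
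$$\{v-\rho^2d\varphi(v)R: v\in TB\}\cong TB,$$
where $R$ is the Reeb field of $\alpha_1$.

Put $s=t-\rho^2/2$. The projection $(t,x,\zeta)\mapsto(s,x)$ takes $\partial_\rho$ to $-\rho\,\partial_s$, and takes $J_1\partial_\rho=\rho^{-1}\partial_\varphi-\rho R$ to $-\rho R$. Hence **in the coordinates $(s,x,\zeta)$, the structure $J_1$ is the product $J_U\times i$.**

**A barrier.** Let $\chi:U\to[0,1]$ have compact support and equal $1$ near $D$. Put
$$\Phi=e^s+c\,\chi(x),\qquad \Psi=\max(\tfrac12,\ e^t,\ \Phi),$$
omitting $\Phi$ outside the chart. We take $0<c<\frac14$ so small that

- $\Phi$ is strictly plurisubharmonic on $\mathbb R\times U$ wherever $e^s\ge\frac14$, and
- $\Phi<\max(\frac12,e^t)$ wherever $\rho\ge\varepsilon/2$.

Then $\Psi$ is continuous and $J_1$-plurisubharmonic on $W$. Write $\Omega=\{\Psi<1\}$ and $\overline\Omega=\{\Psi\le1\}$.

**The boundary condition.** Define $s_0$ by $e^{s_0}=1-c$, and fix a small $\rho_0>0$ with $s_0+\rho_0^2/2<0$. Let
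$$N=\{s=s_0\}\times D\times\{\rho=\rho_0\},\qquad N^*=N\cap\{0<r<\pi\}.$$
Near $N$ we have $t<0$ and $\overline\Omega=\{s\le s_0\}$. The manifold $N$ is totally real where $r>0$, and remains so when extended slightly past $r=\pi$.

Call a loop in $N^*$ *basic* if it has degree $1$ in $\vartheta$ and degree $0$ in $\varphi$. All basic loops are homotopic in $N^*$. Along a basic loop on which $\vartheta$ increases,
$$\oint e^t\lambda_1\ \le\ E:=2\pi\max_{[0,\pi]} b. \tag{1}$$

**The Bishop disks.** On the patch where $r<1$ and $|z|$ is small, we have $\chi=1$. The same calculation as for $s$ shows that
$$w,\qquad \sigma=\exp\left(s-s_0-\tfrac12|w|^2+iz\right),\qquad \zeta$$
are holomorphic coordinates there. In them, $N$ is given by $\sigma=e^{-|w|^2/2}$ and $|\zeta|=\rho_0$, while $|\sigma|\le e^{-|w|^2/2}$ on $\overline\Omega$.

Let $Z$ and $\overline Z$ be the parts of $\overline\Omega$ in this patch where $\operatorname{Re}\sigma>1-\eta$ and $\operatorname{Re}\sigma\ge1-\eta$, respectively. For small $\eta$, the quantities $w$, $z$ and $s-s_0$ are small on $\overline Z$. The condition $t\le0$ then forces $\rho<\varepsilon/2$. So $\overline Z$ is a compact subset of the patch.

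It contains the *Bishop disks*
$$\{|w|\le\beta,\ \ \sigma=e^{-\beta^2/2},\ \ \zeta=\rho_0e^{i\varphi}\},\qquad 0<\beta\le\beta_0,\quad\varphi\in S^1,$$
where $e^{-\beta_0^2/2}=1-\eta$. Their boundaries are basic. Their linearized boundary problem is triangular in $(w,\sigma,\zeta)$, with diagonal entries of Maslov index $2,0,0$. Hence these disks are regular, and every basic loop has Maslov index $2$.

**The negative end.** Multiply $\lambda$ by a small constant so that the hypersurface $e^t\lambda_1=\lambda$ lies in $\{t<-2\}$. Let $W_-$ be the closed region below it.

We claim that $\lambda$ has arbitrarily small nondegenerate perturbations $f\lambda$ whose Reeb flows preserve $\Lambda$. Invariance means that $df$ vanishes on the symplectic normal bundle of $\Lambda$. By Baire's theorem, it suffices to achieve nondegeneracy up to any given period, and we do this in three steps.

1. Choose $f|_\Lambda$ to make the flow within $\Lambda$ nondegenerate.
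2. Adjust the normal Hessian of $f$ along the finitely many relevant orbits in $\Lambda$, to make their normal return maps nondegenerate.
3. All other orbits within the period bound now stay away from $\Lambda$. Make them nondegenerate by the usual perturbation, supported off $\Lambda$.

By Arzelà–Ascoli and lower semicontinuity of the index, we may therefore assume that **$\lambda$ is nondegenerate, and its contractible orbits of period at most $E$ have $CZ\ge2$.**

**The almost complex structure.** Since both Reeb flows preserve $\Lambda$, there is a compatible $J$ on $W$ which equals $J_1$ for $t\ge-1$, is adapted to $\lambda$ on $W_-$, and preserves $TH$. This is where the invariance of $\Lambda$ is needed.

Let $\mathcal N$ be a thin compact neighborhood of $N\setminus Z$, inside the chart, on which $r>0$ and $t>-1$. We perturb $J$ generically in
$$\mathcal O=\Omega\setminus\left(W_-\cup H\cup\overline Z\cup\mathcal N\right).$$
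Afterwards $H$ is still $J$-holomorphic. Also $J=J_1$ outside $\Omega$, on $\overline Z$, and near $N$.

## Proof of Proposition 1.

**Lemma 1.** Let $u$ be a nonconstant punctured disk with boundary in $N$, smooth up to the boundary, which misses $H$.

**(i)** The curve $u$ lies in $\overline\Omega$, no open piece of it lies in $\{\Psi=1\}$, and only its boundary meets $N$.

**(ii)** Its boundary lies in $N^*$, and $\vartheta$ has positive derivative along it.

**(iii)** If its boundary is basic, then either $u$ is a Bishop disk, or $u$ misses $Z$ and has an injective point mapped into $\mathcal O$.

**Proof of (i).** The maximum principle gives $\Psi\circ u\le1$.

Suppose an open piece of $u$ lies in $\{\Psi=1\}$. A smaller piece then lies in $\{t=0\}$ or in $\{\Phi=1\}$. The first case is impossible because $e^t$ is strictly plurisubharmonic. In the second case, the projection of the piece to $\mathbb R\times U$ is constant, for the same reason applied to $\Phi$.

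So the piece lies in a disk $\{\text{point}\}\times B$ on which $\Phi=1$. This disk is $J$-holomorphic, since it lies outside $\Omega$, and it meets $\overline\Omega$ in a compact set. By unique continuation it contains all of $u$. Then $u$ has no punctures, and $\zeta\circ u$ is a holomorphic function with no zeros and with constant modulus on the boundary. Hence $u$ is constant, a contradiction.

Near $N$, the function $e^s\circ u$ is subharmonic and at most $e^{s_0}$. We have just seen that it does not equal $e^{s_0}$ on any open set. So no interior point is mapped to $N$.

**Proof of (ii).** By Hopf's boundary lemma, $s\circ u$ has positive outward derivative at each boundary point. Since $\alpha_1\circ J_U=ds$, the form $\alpha_1$ is positive on the tangent to the boundary.

This cannot happen at $r=0$, where $\alpha_1|_D$ vanishes. Nor can it happen at $r=\pi$, where $r$ is maximal along the boundary and $\alpha_1|_D$ is a multiple of $dr$. Elsewhere it says that $d\vartheta>0$.

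**Proof of (iii).** If $u$ lies in a level set of $\sigma$ in $\overline Z$, then $\zeta\circ u$ is constant as in (i). Moreover, $w\circ u$ has constant modulus and degree one on the boundary. So $u$ is a Bishop disk.

Suppose $u$ meets $Z$. Then $\operatorname{Re}\sigma\circ u$ attains a maximum on $u^{-1}(Z)$. Since $\sigma$ is real on $N$, Schwarz reflection lets us treat a boundary maximum as an interior one. So $\sigma\circ u$ is constant on a component of $u^{-1}(Z)$. That component is then both open and closed, and $u$ is a Bishop disk.

Suppose $u$ misses both $Z$ and $\mathcal O$. Then it cannot reach the level $t=-1$, so it has no punctures. It does not lie in $\mathcal N$, because $\theta$ is defined there and has degree one on the boundary. By (i), an open piece of $u$ must lie in $\overline Z\setminus Z$. On that piece $\operatorname{Re}\sigma$, and hence $\sigma$, is constant. The corresponding level set of $\sigma$ is $J$-holomorphic and meets $\overline\Omega$ in a compact set. So it contains $u$, and again $u$ is a Bishop disk.

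Thus any other $u$ misses $Z$ and meets $\mathcal O$. By (i) and (ii), its boundary is embedded and disjoint from its interior, so all points near the boundary are injective. The interior maps properly to the complement of the boundary curve, and hence is a branched cover of a simple curve. The degree of this cover must be one. So injective points are dense, and some are mapped into $\mathcal O$. $\square$

**The moduli spaces.** Let $\mathcal M$ be the space of unparametrized, unpunctured disks which miss $H$ and have basic boundary. Missing $H$ is an open condition. By Lemma 1(iii) and Tool (3), $\mathcal M$ is a smooth surface.

Let $\mathcal M'$ be the corresponding space of disks with at least one puncture, all of whose asymptotic orbits are contractible. By (1) and Stokes' theorem, these orbits have period at most $E$. So each component of $\mathcal M'$ is a manifold of dimension
$$2-\sum_i CZ(\gamma_i)\le0,$$
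and $\mathcal M'$ is countable.

Each curve in $\mathcal M\cup\mathcal M'$ has exactly one boundary point with $\vartheta=0$. Let $\operatorname{ev}(u)\in S^1$ be the value of $\varphi$ there. By Sard's theorem, we can choose a regular value $\varphi_0$ of $\operatorname{ev}|_{\mathcal M}$ which is not in $\operatorname{ev}(\mathcal M')$.

Let $\mathcal C$ be the one-manifold $\mathcal M\cap\operatorname{ev}^{-1}(\varphi_0)$, with the Bishop disks having $\beta<\beta_0/2$ removed. By Lemma 1(iii), it has exactly one boundary point.

**Compactness of $\mathcal C$.** The Bishop disks in $\mathcal C$ form a compact set. So consider a sequence $u_n$ of other disks in $\mathcal C$. They miss $Z$, and have area at most $E$ by (1). Pass to a subsequence converging to a building, and examine its top level.

The symplectic form is exact and there are no positive punctures. By Stokes' theorem, there are no nonconstant spheres in this level, punctured or not.

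A nonconstant disk component has boundary in $N$, so it is not contained in $H$. It cannot meet $H$ either, for then $u_n$ would meet $H$ for large $n$. By Lemma 1(ii), its boundary has positive degree in $\theta$.

These degrees add up to one. So there is exactly one nonconstant component $u$. Its boundary is basic, and $\operatorname{ev}(u)=\varphi_0$.

Any asymptotic orbit of $u$ is homotopic to a loop in one of the disks $u_n$, and so is contractible. Since $\varphi_0\notin\operatorname{ev}(\mathcal M')$, the curve $u$ has no punctures. The building therefore has no lower levels and, by stability, no constant components. Thus $u_n\to u$ in $\mathcal C$.

So $\mathcal C$ is a compact one-manifold with one boundary point. This contradiction proves Proposition 1. $\square$

**Remark.** The manifold $N$ also bounds the small holomorphic disks $\{\text{point}\}\times\{\rho\le\rho_0\}$. If these could bubble off, there would be no contradiction. Each of them crosses $H$, and that is what excludes them.

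## Proof of Proposition 2.

The notation in this section is independent of the last two. Suppose that $M$ is as in Proposition 2 and has a closed geodesic of index at most $1$. We may take it to be prime, since iteration does not lower the index.

Multiply the metric by $1+\epsilon f$, where $f\ge0$ vanishes on this geodesic and has positive definite normal Hessian along a short arc of it. The curve remains a geodesic. Its index form increases by a semidefinite term which is positive on nonzero normal Jacobi fields. So for small $\epsilon>0$ it is nondegenerate, with the same index, and it survives further small perturbations.

By Tool (4) and a rescaling, we may now assume that all closed geodesics are nondegenerate and that
$$\delta\le K\le1,\qquad\delta=0.2489 .$$
Put $k=\sqrt{(1+\delta)/2}$ and $\kappa=(1-\delta)/2$. We will use the bounds
$$0.79<k<0.791,\qquad\kappa<0.376,\qquad\pi/\sqrt\delta<2.0045\,\pi .$$
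We write $L(c)$ for the length of a loop $c$.

### Measuring holonomy.

The metric connections $\nabla^\pm_v=\nabla_v\pm k\,v\times(\cdot)$ both have curvature $R-k^2R_1$, where $R_1$ is the curvature tensor of constant curvature $1$. In dimension three, the eigenvalues of the curvature operator are sectional curvatures. So on an orthonormal pair, $R-k^2R_1$ is an infinitesimal rotation of angular speed at most $\kappa$.

Using the spin structure, lift the holonomy of $\nabla^\pm$ around $c$ to $\operatorname{Spin}(3)$. There it has a rotation angle in $[0,2\pi]$, which is its distance from the identity in a bi-invariant metric. Let $\Theta(c)$ be the larger of the two angles. Since the variation of holonomy is the integral of curvature,
$$|\Theta(c)-\Theta(c')|\le\kappa\cdot(\text{area of any homotopy from }c\text{ to }c'). \tag{2}$$
In particular, $\Theta$ is continuous under uniform convergence of loops of bounded length.

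Now let $c$ be a closed $C^{1,1}$ curve of length $L$, with unit tangent $T$ and $|\nabla_TT|\le\mu$. Along $c$, the connection
$$\nabla'_T=\nabla_T-(T\times\nabla_TT)\times(\cdot)$$
keeps $T$ parallel. Its lifted holonomy is a rotation about $T$ through some angle $\psi$ modulo $4\pi$. Let $\theta\in[0,\pi]$ be the distance from $\psi$ to $2\pi\mathbb Z$. Then $c$ has a periodic unit normal field $V$ with
$$\nabla'_TV=\pm(\theta/L)\,T\times V .$$

The connections $\nabla'_T\pm k\,T\times(\cdot)$ have holonomy angles $\psi\mp kL$. They differ from $\nabla^\pm_T$ by terms of size at most $\mu$, so the corresponding holonomies differ by at most $\mu L$.

By symmetry, suppose $0\le\psi\le2\pi$. If $\pi\le kL\le2\pi$, the distance from $\psi+kL$ to $4\pi\mathbb Z$ is
$$\min(\psi+kL,\ 4\pi-\psi-kL)\ \ge\ \theta+2\pi-kL .$$
Hence
$$\theta\le\Theta(c)+(k+\mu)L-2\pi\qquad\text{when }2\pi\le L\le2.0045\,\pi. \tag{3}$$

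If $c$ is a geodesic and $\theta/L<\sqrt\delta$, its index form is negative definite on the span of $V$ and $T\times V$. So
$$\text{a closed geodesic of index at most }1\text{ has }\ L\sqrt\delta\le\theta\le\pi. \tag{4}$$

### Short loops.

**Lemma 2.** Suppose $c$ can be contracted through loops of length less than $2\pi$. Then $c$ is not a closed geodesic, and $\Theta(c)<0.752\,\pi$.

**Proof.** Since $K\le1$, the exponential map at $c(0)$ is nonsingular on the open ball of radius $\pi$. The two halves of $c$ lift to paths in this ball starting at the origin. The condition that the lifts end at the same point is open and closed along the contraction, so it holds for $c$. It fails for a closed geodesic, whose halves lift to opposite rays.

For the estimate, we may approximate and assume that $c$ is a geodesic polygon. Write its closed lift as $r(t)v(t)$, with $|v|=1$ and $r<\pi$. Span $c$ by the cone $\exp(\rho\,v(t))$, $0\le\rho\le r(t)$, and let $X_t(\rho)$ be its $t$-derivative.

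By Rauch comparison, $|X_t(\rho)|/\sin\rho$ is nondecreasing in $\rho$. Define $\varphi(t)$ by $\varphi'=|X_t(r)|/\sin r$. Then the cone has area at most
$$\oint(1-\cos r)\,d\varphi .$$

Read $(r,\varphi)$ as polar coordinates about the north pole of the unit 2-sphere. By the Gauss lemma, this gives a closed curve through that pole of length $L(c)<2\pi$. Such a curve lies in an open hemisphere, which must omit the south pole.

On this hemisphere, $(1-\cos r)\,d\varphi$ is a primitive of the area form. So is $(1-\cos\hat r)\,d\hat\varphi$, in polar coordinates about the center of the hemisphere. The two have the same integral around the curve, and the second has norm $\tan(\hat r/2)\le1$. Hence the cone has area at most $L(c)$, and (2) gives $\Theta(c)\le2\pi\kappa<0.752\,\pi$. $\square$

### The first geodesic of index one.

Follow the component of the point curves in $\{L<\ell\}$ as $\ell$ increases. The loop space is connected, so this component eventually contains our geodesic of index at most $1$. By Tool (4), there is a first level $\ell_1$ at which a closed geodesic $\gamma$ of index $1$ is attached to it.

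Let $\mathcal B$ be the component of the point curves in $\{L<\ell_1\}$. Then $\gamma$ lies in the closure of $\mathcal B$. No other component has been joined to that of the point curves below the level $\ell_1$. So $\mathcal B$ contains no closed geodesic of index $0$, and $\mathcal B\cap\{L<\ell\}$ is connected for all $\ell\le\ell_1$.

Lemma 2 and (4), applied to $\gamma$, give
$$2\pi\le\ell_1<2.0045\,\pi .$$
Lemma 2 then also shows that
$$\text{every }c\in\mathcal B\text{ with }\Theta(c)\ge0.752\,\pi\text{ has }L(c)\ge2\pi. \tag{5}$$

On the other hand, (3) with $\mu=0$ and (4) give
$$\Theta(\gamma)\ge2\pi-(k-\sqrt\delta)\,\ell_1>1.4\,\pi .$$
So there is a loop $c_0\in\mathcal B$ with $\Theta(c_0)>\pi$. We will use it to contradict (5).

### A nearly geodesic loop of intermediate holonomy.

Set $\mu=0.03$, and minimize
$$G(c)=L(c)+\frac\mu\kappa\max(\pi-\Theta(c),\,0)$$
over all $c\in\mathcal B$ with $\Theta(c)\ge0.752\,\pi$.

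We can take a minimizing sequence with $L\le G\le G(c_0)=L(c_0)<\ell_1$. When parametrized at constant speed, it has a uniformly convergent subsequence. The limit $c$ lies in $\mathcal B$, because sufficiently close loops of length at most $L(c_0)$ can be joined, by way of inscribed polygons, through loops shorter than $\ell_1$. Since $L$ is lower semicontinuous and $\Theta$ is continuous, $c$ is a minimizer.

By (5), we have $2\pi\le L(c)\le G(c)<2.0045\,\pi$. Therefore
$$\pi-\Theta(c)<0.0045\,\pi\,\kappa/\mu<0.057\,\pi,$$
so the constraint on $\Theta$ is inactive at $c$. If $\Theta(c)>\pi$, then $c$ would be a local minimum of length, and hence a closed geodesic of index $0$ in $\mathcal B$. Thus
$$0.943\,\pi<\Theta(c)\le\pi. \tag{6}$$

By minimality and (2), a small deformation of $c$ decreases length by at most $\mu$ times the area swept out. With $c$ parametrized by arc length, this gives
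$$\left|\int\langle T,\nabla_TX\rangle\right|\le\mu\int|X|$$
for every variation field $X$. So $c$ is $C^{1,1}$, with $|\nabla_TT|\le\mu$. Writing $L=L(c)$, we get from (3) and (6) that
$$\theta/L\le k+\mu-\pi/L<0.323 . \tag{7}$$

### Shortening this loop.

Let $V$ be the periodic unit normal field along $c$ constructed above, and put $m=\langle V,\nabla_TT\rangle$. Replacing $V$ by $-V$ if necessary, we have $\int m\ge0$. Consider the loops
$$c_s=\exp(sV),\qquad 0\le s\le\tfrac14 .$$

At almost every point of $c$, the velocity of $c_s$ is a normal Jacobi field $X(s)$ along the geodesic $s\mapsto\exp(sV)$, with
$$X(0)=T,\qquad X'(0)=\pm(\theta/L)\,T\times V-mT .$$
In a parallel frame of the normal plane, $X''=-SX$, where $S$ is symmetric with eigenvalues in $[\delta,1]$. Put $q=|X|$ and $p=\det(X,X')$. Then
$$q''=\frac{p^2}{q^3}-\frac{\langle SX,X\rangle}{q},\qquad|p'|\le\kappa\,q^2 .$$
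Initially $q=1$ and $q'=-m$, with $|m|\le0.03$, and $|p|<0.323$ by (7).

As long as $0.96\le q\le1.01$ and $s\le\frac14$, we have $|p|\le0.323+0.384\,s$. It follows that
$$-1.01\ \le\ q''\ \le\ \frac{(0.323+0.384\,s)^2}{0.96^3}-0.96\,\delta\ \le\ -0.12+0.33\,s\ <\ 0 .$$
These inequalities keep $q$ strictly between $0.96$ and $1.01$, so they hold on all of $[0,\frac14]$. Integrating twice,
$$q(s)\le1-ms-0.06\,s^2+0.055\,s^3 .$$
Integrating this along $c$, we obtain
$$L(c_s)\le(1-0.06\,s^2+0.055\,s^3)\,L\le L .$$

So every $c_s$ lies in $\mathcal B$, and
$$L(c_{1/4})\le0.9972\cdot2.0045\,\pi<2\pi .$$
The homotopy $c_s$ has area at most $L/4$. By (2) and (6),
$$\Theta(c_{1/4})\ge0.943\,\pi-\kappa L/4>0.754\,\pi .$$
The last two inequalities contradict (5). This proves Proposition 2. $\square$

## Proof of the Main Theorem.

**(a)** Suppose the universal cover of $(M,\xi_F)$ contains an overtwisted disk. The group $\pi_1M$ is residually finite, by [Hempel, 1987] together with geometrization. So this disk embeds in a finite cover, which we may choose so that $F$ is orientable there. The hypothesis on contractible closed geodesics passes to covers. We may therefore assume that $\xi_F$ itself is overtwisted, that $A$ and $\alpha$ are globally defined, and that $M$ is oriented by $\alpha\wedge d\alpha$.

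Regard $A$ as an embedding of $M$ in its unit tangent bundle $(Y,\lambda)$. Then $A^*\lambda=\alpha$, so $\Lambda=A(M)$ is an overtwisted contact submanifold. It is invariant under the Reeb flow because the leaves of $F$ are geodesics. By Tool (2), every contractible closed Reeb orbit has lower Conley–Zehnder index at least $2$. This contradicts Proposition 1.

**(b)** By Tool (1), $\xi_F$ is a contact structure. The universal cover of $M$ is closed by Myers' theorem, and each contractible closed geodesic lifts to it with the same index. By Proposition 2, that index is at least $2$. So $\xi_F$ is universally tight by (a).

Finally, the universal cover is diffeomorphic to $S^3$ [Hamilton, 1982], and every tight contact structure on $S^3$ is diffeomorphic to the standard one [Eliashberg, 1992]. $\square$

## Next steps.

**(1)** We have not optimized the constant $0.249$. Proposition 2 fails at pinching $1/5$: on the Berger sphere whose Hopf fibres are shortened by the factor $1/\sqrt2$, the curvatures fill $[1/2,\,5/2]$ and the fibres have index $0$. Does it hold for every pinching constant greater than $1/5$?

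**(2)** Is $\xi_F$ tight whenever $M$ has positive curvature? We do not settle this. By (a), any counterexample must contain a contractible closed geodesic of index $0$ or $1$.

## References.

1971 E. Ruh, *Curvature and differentiable structure on spheres*, Comment. Math. Helv. 46.

1976 J. J. Duistermaat, *On the Morse index in variational calculus*, Adv. Math. 21.

1978 W. Klingenberg, *Lectures on Closed Geodesics*, Springer.

1982 D. V. Anosov, *On generic properties of closed geodesics*, Izv. Akad. Nauk SSSR Ser. Mat. 46.

1982 R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17.

1987 J. Hempel, *Residual finiteness for 3-manifolds*, Ann. of Math. Studies 111.

1992 Y. Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier 42.

1993 H. Hofer, *Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three*, Invent. Math. 114.

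1994 U. Abresch and W. Meyer, *Pinching below 1/4, injectivity radius, and conjugate radius*, J. Differential Geom. 40.

1999 H. Hofer, K. Wysocki and E. Zehnder, *A characterization of the tight 3-sphere II*, Comm. Pure Appl. Math. 52.

2003 F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7.

2005 C. Liu, *The relation of the Morse index of closed geodesics with the Maslov-type index of symplectic paths*, Acta Math. Sinica 21.

2006 K. Niederkrüger, *The plastikstufe – a generalization of the overtwisted disk to higher dimensions*, Algebr. Geom. Topol. 6.

2007 K. Cieliebak and K. Mohnke, *Symplectic hypersurfaces and transversality in Gromov–Witten theory*, J. Symplectic Geom. 5.

2008 H. Geiges, *An Introduction to Contact Topology*, Cambridge Univ. Press.

2009 P. Albers and H. Hofer, *On the Weinstein conjecture in higher dimensions*, Comment. Math. Helv. 84.

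2010 K. Niederkrüger and F. Presas, *Some remarks on the size of tubular neighborhoods in contact topology and fillability*, Geom. Topol. 14.

2012 J. Etnyre, R. Komendarczyk and P. Massot, *Tightness in contact metric 3-manifolds*, Invent. Math. 188.

2012 D. McDuff and D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., Amer. Math. Soc.

2013 T. Ekholm, J. Etnyre, L. Ng and M. Sullivan, *Filtrations on the knot contact homology of transverse knots*, Math. Ann. 355.

2015 A. Aazami, *The Newman–Penrose formalism for Riemannian 3-manifolds*, J. Geom. Phys. 94.

2015 U. Frauenfelder and K. Zehmisch, *Gromov compactness for holomorphic discs with totally real boundary conditions*, J. Fixed Point Theory Appl. 17.

2016 J. Ge and Y. Huang, *1/4-pinched contact sphere theorem*, Asian J. Math. 20; arXiv:1304.5224.

2016 A. Harris and G. Paternain, *Conformal great circle flows on the 3-sphere*, Proc. Amer. Math. Soc. 144.

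2016 C. Wendl, *Lectures on Symplectic Field Theory*, arXiv:1612.01009.

2018 H. Gluck, *Great circle fibrations and contact structures on the 3-sphere*, arXiv:1802.03797.

2019 H. Gluck and J. Yang, *Great circle fibrations and contact structures on odd-dimensional spheres*, arXiv:1901.06370.

2020 L. Côté and F.-S. Fauteux-Chapleau, *Homological invariants of codimension 2 contact submanifolds*, arXiv:2009.06738.

2024 T. Becker, *Geodesic vector fields, induced contact structures and tightness in dimension three*, arXiv:2403.12903.
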